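\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\M}{\mathbb{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_{\mathrm f}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Norton's strengthened Generalized Moonshine conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

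\begin{document}

\begin{abstract}
Carnahan proved that the generalized moonshine function $Z(g,h;\tau)$ of a commuting pair in the Monster is constant or a Hauptmodul. Norton conjectured more: the constants in the transformation laws are $24$th roots of unity, and after a rational translation of $\tau$ the Fourier coefficients generate fields with Galois group of exponent~$2$. We prove both statements for a single normalization. In fact the translated coefficients lie in $\Q(\zeta_{24})$, except that $\sqrt5$, $\sqrt{-7}$ or $\sqrt{-11}$ may be needed when $|\langle g,h\rangle|$ is divisible by $25$, $49$ or $121$. We also show that every $Z(g,h;\tau)$ becomes invariant under some $\Gamma_0(N)$ after an affine change of variable.
\end{abstract}

\maketitle

\section{Introduction}

Let $V=V^\natural$ be the moonshine module \cite{FLM}, let $\M=\Aut V$ be the Monster, and let $V(g)$ be the irreducible $g$-twisted $V$-module. A \emph{lift} of $h\in C_\M(g)$ is a linear automorphism $\tilde h$ of $V(g)$ with $\tilde h v_n\tilde h^{-1}=(hv)_n$ for all modes $v_n$ of all $v\in V$. Lifts exist and are unique up to scalars. A choice of lift defines
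\[ Z(g,h;\tau)=\Tr\bigl(\tilde h\,q^{L_0-1}\mid V(g)\bigr),\qquad q=e^{2\pi i\tau}. \]
For a matrix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put $(g,h)\gamma=(g^ah^c,g^bh^d)$.

\subsection*{Previous results}
Carnahan \cite[Theorem 4.2.2]{C1}, building on \cite{Bo,DLM,CM,EMS} and work of H\"ohn, proved Norton's Generalized Moonshine conjecture \cite{N1}. Each $Z(g,h;\tau)$ is constant or a Hauptmodul. Up to nonzero complex scalars, it is invariant under conjugation of the pair and satisfies $Z(g,h;\gamma\tau)=Z((g,h)\gamma;\tau)$ for $\gamma\in\SL_2(\Z)$.

The first further question in \cite[\S1.1]{C1} records two strengthenings conjectured by Norton \cite{N2}:
\begin{enumerate}
\item[(N1)] The scalars can be taken to be $24$th roots of unity.
\item[(N2)] For each $(g,h)$ there is $k\in\Q$ such that each coefficient of $Z(g,h;\tau+k)$ generates an extension of $\Q$ whose Galois group has exponent dividing $2$.
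\end{enumerate}
Towards (N1), Carnahan \cite[Theorem 6.2]{C2} reduced the scalars to roots of unity for the nonconstant functions. The scalars are expected to be governed by an anomaly in $H^3(\M,U(1))$. Johnson-Freyd proved, using conformal nets, that this anomaly has order $24$ \cite{JF1}. He also explained the bound $24$ by Galois conjugation \cite{JF2}, assuming regularity of fixed-point subalgebras, which is now the subject of Riesen's preprint \cite{R}.

Towards (N2), Ivanov and Tuite \cite{IT} analysed the pairs of equal prime order $5,7,11,13$ with $g$ Fricke, under assumptions on orbifolds. As far as I know, (N2) has remained open in general.

\subsection*{The result}
For an abelian subgroup $A\subset\M$ put
\[ K_A=\begin{cases}
\Q(\zeta_{24},\sqrt5)&\text{if }25\text{ divides }|A|,\\
\Q(\zeta_{24},\sqrt{-7})&\text{if }49\text{ divides }|A|,\\
\Q(\zeta_{24},\sqrt{-11})&\text{if }121\text{ divides }|A|,\\
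\Q(\zeta_{24})&\text{otherwise.}
\end{cases} \]
The cases are mutually exclusive by (M3) below. The Galois group of $K_A$ is $(\Z/2)^3$ or $(\Z/2)^4$.

\begin{theorem}\label{main}
One can choose lifts of finite order, with $Z(1,h;\tau)$ equal to the McKay--Thompson series $T_h(\tau)$, so that the following hold for every commuting pair $(g,h)$. Put $A=\langle g,h\rangle$.
\begin{enumerate}
\item For $x\in\M$ and $\gamma\in\SL_2(\Z)$ there are $24$th roots of unity $\zeta,\zeta'$ with
\[ Z(xgx^{-1},xhx^{-1};\tau)=\zeta\,Z(g,h;\tau),\qquad Z(g,h;\gamma\tau)=\zeta'\,Z((g,h)\gamma;\tau). \]
\item There is $k\in\Q$ such that all Fourier coefficients of $Z(g,h;\tau+k)$ are algebraic integers in $K_A$.
\item For the same $k$ and some integer $m\ge1$, the function $Z(g,h;m\tau+k)$ is invariant under $\Gamma_0(m^2)$. Thus it is constant or a Hauptmodul for a group containing $\Gamma_0(m^2)$.
\end{enumerate}
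In particular \textup{(N1)} and \textup{(N2)} hold simultaneously. For these lifts, none of $\sqrt5,\sqrt{-7},\sqrt{-11}$ can be omitted from \textup{(2)}.
\end{theorem}

The main new statements are (2) and (3). Part (1) on its own is what \cite{JF1,JF2} lead one to expect. We prove it directly, because we need the particular normalization for (2) and (3).

Part (2) is not a formal consequence of the genus zero property. By (1) it constrains the expansions at \emph{all} cusps, whereas the rational Hauptmodul of $\Gamma_0(25)$, for example, has cusp values generating $\Q(\zeta_5)$.

\subsection*{Method}
We use the action of $\GL_2$ of the finite adeles on modular functions. In \S\ref{s:centre} we use the rational form of $V$ to normalize $Z(g,h)$ so that it is fixed by the scalar matrices. The idea of exploiting this form through the square of the cyclotomic character comes from \cite{JF2}. In \S\ref{s:cusps} we show that $\diag(l^{-1},l)$ acts on $Z(g,h)$ as a translation. This combines Carnahan's theorem with a rationality property of weight one spaces, suggested by the Leech lattice orbifolds of Tuite and Carnahan (see \cite{C2}). In \S\ref{s:proof} we remove all these translations by one change of variable.

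\section{Tools}

\subsection{Modular functions}
Let $\mu$ be the group of all roots of unity, and $\mu_{r^\infty}$ its $r$-primary part. Write $e(t)=e^{2\pi it}$, and extend $e$ from $\Q$ to the finite adeles $\Af$ through $\Af/\Zh=\Q/\Z$. A prime subscript $p$ denotes the $p$-part of a torsion element or abelian group, or the $p$-component of an adele. We regard $\Q_r$, $\Z_r^\times$, $\GL_2(\Q_r)$ as subgroups of $\Af$, $\Zh^\times$, $\GL_2(\Af)$. For $l\in\Zh^\times$, let $\sigma_l$ be the automorphism of $\Q(\mu)$ raising roots of unity to the power $l$. Put
\[ d(l)=\diag(l^{-1},l),\qquad u(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right). \]

Let $\cF_N$ be the field of modular functions for $\Gamma(N)$ with Fourier coefficients in $\Q(\zeta_N)$. By \cite[Chapter 6]{Sh}, $\GL_2(\Af)$ acts on the right on the field $\bigcup_N\cF_N$, with open stabilizers and the following properties. The action of $\GL_2(\Zh)$ on $\cF_N$ factors through $\GL_2(\Z/N)$, and is by $\sigma_{\det}$ on constants. For $\gamma\in\GL_2(\Q)^+$ we have $f^\gamma=f\circ\gamma$. For $f=\sum a_\nu q^\nu$, $l\in\Zh^\times$ and $t\in\Af$,
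\[ f^{\diag(1,l)}=\sigma_lf:=\sum\sigma_l(a_\nu)q^\nu,\qquad f^{u(t)}=\sum e(\nu t)a_\nu q^\nu. \]
Since $\Q$ is dense in $\Af$, every $f^{u(t)}$ is a rational translate of $f$. We write $f^{[l]}$ for the image of $f$ under the scalar matrix $l$.

\subsection{The moonshine module}
We use the conventions of \cite{C1}, in which $e(L_0)$ is a lift of $g$ to $V(g)$. \emph{Strongly regular} means simple, rational, $C_2$-cofinite, self-dual and of CFT type. An element $g$ is \emph{Fricke} if $T_g(-1/\tau)=T_g(\tau/N)$ for some $N$.
\begin{enumerate}
\item[(V1)] $V$ is strongly regular and holomorphic of central charge $24$, $V_1=0$, and $V$ has an $\M$-stable $\Q$-form \cite{FLM,DLM,C3}.
\item[(V2)] The character of $V(g)$ is $T_g(-1/\tau)$. If $g$ is Fricke, the lowest weight of $V(g)$ is $1-1/N$, it has multiplicity one, and $V(g)_1=0$. Otherwise all weights are at least $1$. All weights are positive if $g\ne1$ \cite[\S2.2]{C1}.
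\item[(V3)] If $f=Z(g,h)$ is nonconstant, its invariance group $\Gamma_f$ is discrete and contains some $\Gamma(N)$, and $f$ maps $\Gamma_f\backslash(\HH\cup\mathbb P^1(\Q))$ bijectively to $\mathbb P^1(\C)$ \cite[\S4.2]{C1}.
\end{enumerate}
As $\Gamma_f$ is commensurable with the modular group, it lies in $\PGL_2(\Q)^+$.

\subsection{The Monster}
The following facts come from the tables in \cite{ATLAS,CN}.
\begin{enumerate}
\item[(M1)] The primes whose square divides $|\M|$ are $2,3,5,7,11,13$.
\item[(M2)] Every non-Fricke element of $2$-power order has a power in class $2B$. The only non-Fricke class of order $3$ is $3B$, and its centralizer $3^{1+12}.2\mathrm{Suz}$ is perfect. There is no element of order $9r$ with $r\ge7$ prime.
\item[(M3)] No abelian subgroup has order divisible by $5^27^2$, $5^211^2$, $7^211^2$ or $3^27^2$.
\item[(M4)] A Sylow $13$-subgroup $P$ is extraspecial of order $13^3$ and exponent $13$. Its normalizer $P{:}(3\times4S_4)$ induces all scalars on $P/Z(P)$. Subgroups of order $13^2$ are self-centralizing.
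\end{enumerate}
For the first three cases of (M3), elements of order $35$ or $55$ have centralizers of order $2100$, $70$ or $110$, and there is no element of order $77$. For the last case, let $x$ be an element of order $7$ in such a subgroup $A$. If $x\in7A$, then $C_\M(x)=7\times\mathrm{He}$. Elements of order $7$ in $\mathrm{He}$ have centralizers of order $1176$, $1029$ or $49$, none divisible by $9$, so this is impossible. If $x\in7B$, then $A_3$ is a Sylow $3$-subgroup of $C_\M(x)=7^{1+4}{:}2A_7$. So $A$ meets class $21D$, whose centralizer order $504$ is not divisible by $49$.

For the last assertion of (M4), centralizers of elements of order $13$ involve only the primes $2,3,13$, and no element of order $26$ or $39$ has centralizer order divisible by $13^2$.

\section{Exact transformation laws}

Fix a commuting pair $(g,h)$ and put $A=\langle g,h\rangle$. The first proposition assembles known orbifold theory.

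\begin{proposition}\label{orb}
The algebra $V^A$ is strongly regular. Its irreducible modules $W_x$ form, under fusion, an abelian group $D$ of order $|A|^2$. The conformal weight modulo $1$ is a quadratic form $w\colon D\to\Q/\Z$ with nondegenerate bilinear form $b$. The characters $\chi_x=\Tr(q^{L_0-1}\mid W_x)$ satisfy
\begin{equation}\label{weil}
\chi_x(\tau+1)=e(w(x))\chi_x(\tau),\qquad \chi_x(-1/\tau)=\frac1{|A|}\sum_{y\in D}e(-b(x,y))\chi_y(\tau).
\end{equation}
There is a surjective homomorphism $\pi\colon D\to A$ with $V(a)=\bigoplus_{\pi(x)=a}W_x$. Its kernel $I$ satisfies $w|_I=0$ and $I=I^\perp$. For $y\in D$, the operator on $V(a)$ acting on each $W_x$ by $e(b(x,y))$ is a lift of $\pi(y)$.
\end{proposition}

\begin{proof}
Strong regularity holds because $A$ is solvable \cite{CM}.

We check that lifts of elements of $A$ commute on $V(a)$ for each $a\in A$. Write $a=a_0^j$, where $a_0$ belongs to a generating pair $a_0,c_0$ of $A$. On $V(a_0)$ the lift $e(L_0)$ of $a_0$ commutes with the lifts of $c_0$. Hence $c_0$ fixes the classes of the irreducible $V^{\langle a_0\rangle}$-submodules of $V$ and of $V(a_0)$. These generate the fusion group of $V^{\langle a_0\rangle}$ \cite[\S5]{EMS}, so $c_0$ fixes every class. The eigenspaces of a lift of $a_0$ on $V(a)$ are pairwise nonisomorphic irreducible $V^{\langle a_0\rangle}$-modules. They are therefore preserved by the lifts of $c_0$, as required.

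By \cite{DRX} and (V2), each $V(a)$ thus splits into $|A|$ joint eigenspaces, and these $|A|^2$ spaces are exactly the irreducible $V^A$-modules. The squares of their quantum dimensions sum to $|A|^2$. Quantum dimensions are at least $1$, so all equal $1$ and the modules are simple currents \cite{DJX}. The statements about $w$ and \eqref{weil} are then in \cite[\S3]{EMS}.

The eigenspaces $V^\alpha\subset V$, for $\alpha\in\Hom(A,\C^\times)$, form a subgroup $I\subset D$, which we identify with $\Hom(A,\C^\times)$. We have $w|_I=0$, and $I=I^\perp$ by counting. Define $\pi$ by $\alpha(\pi(x))=e(b(\alpha,x))$. If $W_x\subset V(a)$, the modes of $V^\alpha$ map $W_x$ nontrivially into $W_{x+\alpha}$. Since $e(L_0)$ lifts $a$, we get $\alpha(a)=e(w(x+\alpha)-w(x))=e(b(\alpha,x))$, so $\pi(x)=a$. The same observation gives the last assertion.
\end{proof}

By a \emph{trace for $(g,h)$} we mean a nonzero function $\Tr(\tilde hq^{L_0-1}\mid V(g))$ with $\tilde h$ a lift of finite order. Pairs with $Z(g,h)=0$ have no traces and need no further attention. For any other pair the traces form one orbit under $\mu$. Conjugate pairs have the same traces, because conjugation identifies the twisted modules and their lifts.

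Choose $x_1,x_2\in D$ with $\pi(x_1)=g$ and $\pi(x_2)=h$. Define $\iota\colon\Z^2\to D$ by $\iota(e_i)=x_i$. Lift $w\circ\iota$ to a $\Q$-valued quadratic form on $\Z^2$, with bilinear form $B$, so that $B(v,v)/2\equiv w(\iota v)$. For an integral matrix $X$ with columns $v_1,v_2$ put
\begin{equation}\label{defF}
F_X=F(v_1,v_2)=e\bigl(B(v_1,v_2)/2\bigr)\sum_{\alpha\in I}e\bigl(b(\alpha,\iota v_2)\bigr)\chi_{\iota v_1+\alpha}.
\end{equation}
This is a rank two version of the ``unrolling'' in \cite[\S2.3]{C1}. Choose $N$ such that $ND=0$ and $NB/2$ is integral. Then $F_X$ depends only on $X$ modulo $N$, so it makes sense for $X\in\GL_2(\Zh)$.

\begin{lemma}\label{equiv}
We have $F_X\in\cF_N$ and $(F_X)^Y=F_{XY}$ for $X,Y\in\GL_2(\Zh)$. Every trace $f$ for $(g,h)$ lies in $\mu F_1$, and $f^X$ is a trace for $(g,h)X$.
\end{lemma}

\begin{proof}
The first formula of \eqref{weil} gives $F(v_1,v_2)(\tau+1)=F(v_1,v_1+v_2)(\tau)$. Applying the second and summing over $\alpha\in I=I^\perp$ gives
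\[ F(v_1,v_2)(-1/\tau)=e\bigl(B(v_1,v_2)/2\bigr)\sum_{\alpha\in I}e\bigl(-b(\iota v_1,\iota v_2+\alpha)\bigr)\chi_{\iota v_2+\alpha}(\tau)=F(v_2,-v_1)(\tau). \]
The $\chi_x$ have integer coefficients, so $\sigma_lF(v_1,v_2)=F(v_1,lv_2)$. This proves the first statement. By Proposition \ref{orb}, the operator $R_X$ on $V(\pi\iota v_1)$ that acts on $W_{\iota v_1+\alpha}$ by $e(b(\alpha,\iota v_2))$ is a lift of $\pi\iota v_2$ of finite order. The second statement follows.
\end{proof}

\begin{lemma}\label{local}
Let $f$ be a trace for $(g,h)$, let $r$ be a prime, and let $X\in\GL_2(\Z_r)$. Suppose that $(g,h)X=(g,h)$, or that $A$ is an $r$-group and $(g,h)X$ is conjugate to $(g,h)$. Then $f^X\in\mu_{r^\infty}f$.
\end{lemma}

\begin{proof}
Write $f=\zeta F_1$. As $X$ is the identity away from $r$, both $\zeta^{\det X-1}$ and the ratio of the prefactors in \eqref{defF} for $X$ and $1$ lie in $\mu_{r^\infty}$. It remains to compare $R_X$ with $R_1$.

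In the first case $\iota v_2-x_2\in I$, and $\delta=\iota v_1-x_1\in I$ has $r$-power order. Thus $R_X=e(-b(\delta,x_2))R_1$. In the second case conjugation carries $R_X$ to a lift of $h$ on $V(g)$. This lift and $R_1$ both have $r$-power order, so their ratio lies in $\mu_{r^\infty}$.
\end{proof}

\section{The action of the scalars}\label{s:centre}

Call a trace $f$ \emph{normalized} if $f^{[l]}=f$ for all $l\in\Zh^\times$. The aim of this section is the following.

\begin{proposition}\label{normal}
If $(g,h)$ has a trace, then it has a normalized trace, unique up to a $24$th root of unity.
\end{proposition}

By (V1), each $\sigma\in\Aut\C$ acts semilinearly on $V$, commuting with $\M$. A module $W$ for a $\sigma$-stable subalgebra has a conjugate $W^\sigma$. It comes with a $\sigma$-semilinear bijection $\phi\colon W\to W^\sigma$ satisfying
\begin{equation}\label{semi}
\phi\,v_n=(\sigma v)_n\,\phi.
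\end{equation}
The same construction applies to twisted modules. If $\sigma$ fixes the eigenvalues of $a\in\M$, then $V(a)^\sigma$ is again $a$-twisted. Hence there is a $\sigma$-semilinear bijection $\phi$ of $V(a)$ satisfying \eqref{semi}. Conjugation by $\phi$ multiplies each lift by a scalar.

Let $\sigma$ restrict to $\sigma_l$ on $\Q(\mu)$, and define a permutation $\rho$ of $D$ by $W_x^\sigma\cong W_{\rho x}$. The weights are rational, so $\chi_{\rho x}=\chi_x$. Intertwining operators can be conjugated coefficient by coefficient, so $\rho$ is additive. Thus $\rho$ is an isometry of $(D,w)$. It acts on $I$ by multiplication by $l$. Therefore $b(l\rho x,\alpha)=b(x,\alpha)$ for $\alpha\in I$, which means $l\rho x-x\in I$. Substituting $\chi_{lx_1+\alpha}=\chi_{l\rho x_1+l\alpha}$ in \eqref{defF} and reindexing gives
\begin{equation}\label{scalar}
F_1^{[l]}=e\bigl((l^2-1)B(e_1,e_2)/2-b(l\rho x_1-x_1,x_2)\bigr)F_1.
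\end{equation}

So every trace $f$ satisfies $f^{[l]}=\psi(l)f$ for a locally constant function $\psi\colon\Zh^\times\to\mu$. Scalars commute and act on constants by $\sigma_{l^2}$. Hence
\begin{equation}\label{cocycle}
\psi(ll')=\psi(l)^{l'^2}\psi(l'),\qquad \psi(l)^{l'^2-1}=\psi(l')^{l^2-1}.
\end{equation}
Replacing $f$ by $\zeta f$ multiplies $\psi(l)$ by $\zeta^{l^2-1}$. This cannot change $\psi_p$ on $\Z_r^\times$ when $r\ne p$, so these values must be shown to be trivial. For $p=2$ we use the Leech lattice $\Lambda$.

Give $V_\Lambda$ its standard $\Q$-form. Let $O(\hat\Lambda)=2^{24}.\mathrm{Co}_0$ be the group of automorphisms of $V_\Lambda$ that lift isometries $c$ of $\Lambda$ by $e^\alpha\mapsto\pm e^{c\alpha}$. Let $\Theta\subset\C^\times$ be the group of numbers some $2^j$th power of which lies in the group generated by the $1-\zeta$ with $1\ne\zeta\in\mu_{2^\infty}$. Then $\Theta$ contains $2$ and $\mu_{2^\infty}$, and $\Q(\Theta)$ is unramified at every odd prime.

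\begin{lemma}\label{leech}
Let $G\subset O(\hat\Lambda)$ be a $2$-group, and let $\sigma\in\Aut\C$ fix $\Theta$ pointwise. Then $W^\sigma\cong W$ for every irreducible $V_\Lambda^G$-module $W$.
\end{lemma}

\begin{proof}
By \cite{CM,DRX}, $W$ is a multiplicity space for the projective action of $C_G(a)$ on the irreducible twisted module $V_\Lambda(a)$, for some $a\in G$. Choose a semilinear bijection $\phi$ of $V_\Lambda(a)$ satisfying \eqref{semi}. It suffices to show that $\phi$ commutes with every lift $\tilde c$ of $2$-power order of every $c\in C_G(a)$. Indeed, a choice of such lifts generates a finite $2$-group. Its characters are fixed by $\sigma$, so $\phi$ then preserves each isotypic component.

We recall the structure of $V_\Lambda(a)$ from \cite[\S4.2]{BK}; the derivation there holds for any choice of signs in $a$. Let $\alpha_0$ be the projection of $\alpha\in\Lambda$ to the fixed space of $a$, and let $\alpha_{(n)}$ be the Heisenberg modes. Then
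\[ Y(e^\alpha,z)=z^{\beta_\alpha}U_\alpha\,z^{\alpha_{(0)}}\exp\Bigl(\sum_{n<0}\alpha_{(n)}\frac{z^{-n}}{-n}\Bigr)\exp\Bigl(\sum_{n>0}\alpha_{(n)}\frac{z^{-n}}{-n}\Bigr), \]
where $\beta_\alpha=(|\alpha_0|^2-|\alpha|^2)/2\in\Z[1/2]$. The operator $U_\alpha$ commutes with the nonzero Heisenberg modes and shifts the zero-mode weights by $\alpha_0$. Moreover
\begin{equation}\label{bk}
U_\alpha U_{\alpha'}\in\Theta\,U_{\alpha+\alpha'},\qquad U_{a\alpha}=\pm U_\alpha\,e(\beta_\alpha+\alpha_{(0)}).
\end{equation}
Explicitly, if $a$ has order $n$ on $\Lambda$, the constant in the first relation is $\pm n^{(\alpha,\alpha')}\prod_{j=1}^{n-1}(1-e(j/n))^{-(a^j\alpha,\alpha')}$.

Applying the second relation to $\sum_ja^j\alpha$ shows that $\alpha_{(0)}$ is diagonalizable with eigenvalues in $\Z[1/2]$. The formula for $Y(e^\alpha,z)$ now gives $\phi U_\alpha=U_\alpha\phi$ and $\tilde cU_\alpha\tilde c^{-1}=\pm U_{c\alpha}$.

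Let $\Omega$ be the space killed by all positive Heisenberg modes, and let $\Omega_\lambda\ne0$ be one of its weight spaces. It is preserved by $\phi$. Since $V_\Lambda(a)$ is irreducible, the $U_\alpha$ permute the weight spaces of $\Omega$ transitively, and the $U_\delta$ with $\delta_0=0$ act irreducibly on $\Omega_\lambda$. By \eqref{bk}, $U_\delta$ acts on $\Omega_\lambda$ by a scalar in $\Theta$ if $\delta\in(1-a)\Lambda$. Also $n\delta\in(1-a)\Lambda$ whenever $\delta_0=0$. So $\Omega_\lambda$ is an irreducible projective representation of a finite group, and the $U_\delta$ with $\delta_0=0$ span $\End\Omega_\lambda$.

We can therefore choose $\alpha$ such that $C=U_\alpha\tilde c$ preserves $\Omega_\lambda$ and has nonzero trace on it. If $\tilde c$ has order $m$, then $C^m\in\Theta U_\delta$ for some $\delta$ with $\delta_0=0$. Thus $C^{mn}$ acts on $\Omega_\lambda$ by a scalar in $\Theta$. As $mn$ is a power of $2$, the eigenvalues of $C$ on $\Omega_\lambda$ lie in $\Theta$, so $\sigma$ fixes its trace. Write $\phi^{-1}\tilde c\phi=\kappa\tilde c$. Then $\phi^{-1}C\phi=\kappa C$, and taking traces on $\Omega_\lambda$ gives $\kappa=1$.
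\end{proof}

\begin{lemma}\label{cross}
Let $p\in\{2,3\}$ and let $r\ne p$ be a prime. Then $\psi_p(l)=1$ for $l\in\Z_r^\times$.
\end{lemma}

\begin{proof}
Choose $\sigma$ extending $\sigma_l$ whose restriction to $\overline\Q$ lies in an inertia group at $r$. It fixes $\mu_{p^\infty}$, and it fixes $\Theta$ if $p=2$. Let $\phi$ be the corresponding semilinear bijection of $V(g_p)$. Put $x=(x_1)_p$ and $y=(x_2)_p$. By \eqref{scalar}, $\psi_p(l)=e(-b(\rho x-x,y))$. Let $\tilde c$ be the lift $e(b(\,\cdot\,,y))$ of $h_p$ to $V(g_p)$. Since $\phi W_x=W_{\rho x}$,
\[ \phi^{-1}\tilde c\,\phi=\psi_p(l)^{-1}\tilde c. \]
The same equation holds for every lift $\tilde c$ of $h_p$ of $p$-power order. So we need only find one that commutes with $\phi$.

If $g_p$ is Fricke, $\tilde c$ acts on the one-dimensional lowest weight space by an element of $\mu_{p^\infty}$. This space is preserved by $\phi$, so $\psi_p(l)=1$. Assume now that $g_p$ is not Fricke.

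Let $p=3$. By \eqref{cocycle}, $\psi_3$ is a homomorphism on $\Z_r^\times$, hence trivial for $r=2,5$. If $A_r=1$, use Lemma \ref{local}. In the remaining cases, (M2) shows that $g_3\in3B$ and $C_\M(g_3)$ is perfect. The commutator subgroup of the group of all lifts to $V(g_3)$ is finite by Schur's theorem, and it maps onto $C_\M(g_3)$. So it contains a lift of $h_3$ of $3$-power order. Conjugation by $\phi$ fixes all commutators, so we are done.

Let $p=2$. By (M2), $A_2$ contains an element $z\in2B$. Then $V^{\langle z\rangle}\cong V_\Lambda^+$ \cite{FLM}. The automorphism group of this algebra is $2^{24}.\mathrm{Co}_1$ \cite{Shk}. It has trivial centre, and it is induced both by $C_\M(z)$ and by $O(\hat\Lambda)$. The two actions of $\sigma$ on $V_\Lambda^+$, coming from $V$ and from $V_\Lambda$, both commute with this group, so they coincide. Now $V^{A_2}=V_\Lambda^G$ for a $2$-group $G\subset O(\hat\Lambda)$. By Lemma \ref{leech} and Proposition \ref{orb} for $A_2$, the map $\phi$ preserves each irreducible $V^{A_2}$-submodule of $V(g_2)$. On each of these $\tilde c$ acts by an element of $\mu_{2^\infty}$. So $\tilde c$ commutes with $\phi$.
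\end{proof}

\begin{proof}[Proof of Proposition \ref{normal}]
Define $l_p\in\Z_p^\times$ by $l_2=5$ and $l_p=2$ for odd $p$. Since $l_p^2\ne1$, multiplying $f$ by an element of $\mu_{p^\infty}$ achieves $\psi_p(l_p)=1$. This is needed for only finitely many $p$. Then \eqref{cocycle} gives $\psi_p(l)^{l_p^2-1}=1$ for all $l$. So $\psi_p=1$ for $p\ge5$, $\psi^{24}=1$, and $\psi$ is a homomorphism.

The element $l_3$ topologically generates $\Z_3^\times$, so $\psi_3=1$ by Lemma \ref{cross}. The character $\psi_2$ is trivial on $l_2$, on $\Z_r^\times$ for odd $r$, and on $-1\in\Zh^\times$, which acts trivially on all modular functions. These topologically generate $\Zh^\times$. Hence $\psi=1$.

Finally, if $f$ is normalized, then $\zeta f$ is normalized exactly when $\zeta^{l^2-1}=1$ for all $l$, that is, when $\zeta^{24}=1$.
\end{proof}

Choose each nonzero $Z(g,h)$ to be a normalized trace. We may take $Z(1,h)=T_h$: it has rational coefficients and is invariant under some $\Gamma_0(N)$ \cite{Bo}, so it is fixed by $\diag(1,l^2)$ and $d(l)$, hence by the scalar $l$. If $f$ is normalized, so is $f^X$ for $X\in\GL_2(\Zh)$, because scalars are central. Lemma \ref{equiv} and the uniqueness in Proposition \ref{normal} now prove \textbf{part (1) of Theorem \ref{main}}.

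\section{Cusps}\label{s:cusps}

\begin{lemma}\label{wtone}
For $x\in D$ and $l\in\Zh^\times$ we have $\dim(W_{lx})_1=\dim(W_x)_1$. Consequently, if $f$ is a trace, then $f$ and $f^{d(l)}$ have the same constant term.
\end{lemma}

\begin{proof}
If $w(x)\ne0$, both dimensions vanish. Otherwise let $x$ have order $n$. By \cite[Theorem 4.2]{EMS}, $W=\bigoplus_{j\bmod n}W_{jx}$ is a strongly regular vertex operator algebra. It has an automorphism $\theta$ acting on $W_{jx}$ by $e(j/n)$. Let $\mathfrak g$ be its weight one Lie algebra, which is reductive \cite[\S7]{Ma}. Since $V_1=0$, $\theta$ has no nonzero fixed vector in $\mathfrak g$. A finite order automorphism of a nonzero semisimple Lie algebra has a nonzero fixed vector \cite[\S8.1]{Kac}, so $\mathfrak g$ is abelian.

By \cite[\S11]{Ma}, the elements of $\mathfrak g$ whose zero modes have rational eigenvalues on $W$ form a $\Q$-form of $\mathfrak g$. It is preserved by $\theta$. So the characteristic polynomial of $\theta$ on $\mathfrak g$ is rational, and $e(1/n)$ and $e(l/n)$ have equal multiplicity. This is the first statement.

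The constant term of $F_{d(l)}$ is
\[ e\bigl(B(e_1,e_2)/2\bigr)\sum_{\alpha\in I}e(b(l\alpha,x_2))\dim(W_{l^{-1}x_1+\alpha})_1. \]
Replace $l^{-1}x_1+\alpha$ by $x_1+l\alpha$ and reindex. The result is the constant term of $F_1$.
\end{proof}

\begin{proposition}\label{trans}
Let $f$ be a normalized trace and $l\in\Zh^\times$. Then $\sigma_{l^2}f=f^{d(l)}=f^{u(t)}$ for some $t\in\Q$.
\end{proposition}

\begin{proof}
The first equality holds because $\diag(1,l^2)=l\,d(l)$. In particular the same exponents occur in $f$ and $f^{d(l)}$. Choose $\gamma\in\SL_2(\Z)$ with $f^{d(l)}=f\circ\gamma$. If $f$ is constant, take $t=0$.

Otherwise, either both $f$ and $f\circ\gamma$ have a pole at $\infty$, or they have the same finite value there, by Lemma \ref{wtone}. In both cases $f(\gamma\infty)=f(\infty)$ in $\mathbb P^1(\C)$. By (V3) there is $\delta\in\Gamma_f$ with $\delta\gamma\infty=\infty$. Hence $f(\gamma\tau)=f(a\tau+t)$ with $a,t\in\Q$ and $a>0$. Comparing exponents gives $a=1$.
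\end{proof}

The next lemma is an argument of a familiar type from the theory of modular units.

\begin{lemma}\label{unit}
Let $f$ be a normalized trace with a pole or a zero at $\infty$. Then its leading coefficient has the form $\zeta\sqrt c$ with $\zeta\in\mu$ and $c\in\Q_{>0}$.
\end{lemma}

\begin{proof}
At a pole the leading coefficient is a root of unity, by (V2). So suppose $f(\infty)=0$. By (V3), $f$ has no zeros on $\HH$. Let $f\in\cF_N$. For primitive $v\in\Z^2$, let $o(v)$ be the leading exponent of $f\circ\gamma$, where $\gamma\in\SL_2(\Z)$ has first column $v$. It depends only on $v$ modulo $N$. By Proposition \ref{trans} for $f\circ\gamma$, it depends only on the class of $v$ in $\mathbb P^1(\Z/N)$.

Let $P$ be an integral matrix whose determinant is a positive divisor of $N$. Put $\Delta_P(\tau)=j(P,\tau)^{-12}\Delta(P\tau)$, where $\Delta=\eta^{24}$ and $j$ is the usual automorphy factor. This is a weight $12$ form on $\Gamma(N)$ with no zeros on $\HH$. Putting $P\gamma$ in Hermite normal form shows that the expansion $\Delta_P|_{12}\gamma$ has leading coefficient in $\mu\Q^\times$ and leading exponent $\gcd(Pv)^2/\det P$.

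The functions $v\mapsto\gcd(Pv)^2$ span all rational-valued functions on $\mathbb P^1(\Z/N)$. Indeed, they include $\gcd(m,\det(v',v))^2$ for every $m\mid N$ and primitive $v'$. M\"obius inversion over $m$ then gives a nonzero multiple of the indicator function of $v'$.

Hence there are integers $n>0$ and $n_P$ such that $f^n/\prod_P\Delta_P^{n_P}$ has no zeros or poles, including at the cusps. It therefore has weight zero and is constant. Looking at a pole of $f$ shows that the constant lies in $\mu\Q^\times$. Looking at $\infty$ then shows that a positive power of the leading coefficient $a$ of $f$ is rational.

Thus $a/|a|\in\mu$, and $|a|$ is a real element of $\Q(\mu)$ with a rational power. Its conjugates are real and have the same absolute value, so they equal $\pm|a|$. Therefore $|a|^2\in\Q$.
\end{proof}

\section{Coefficient fields and invariance groups}\label{s:proof}

Let $f=\sum a_\nu q^\nu$ be a normalized trace for $(g,h)$. For each prime $r$ put
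\[ H_r=\begin{cases}(\Z_r^\times)^2&\text{if }r\in\{2,3\},\text{ or if }r\in\{5,7,11\}\text{ and }r^2\text{ divides }|A|,\\ \Z_r^\times&\text{otherwise.}\end{cases} \]
The fixed field of $\prod_rH_r$ in $\Q(\mu)$ is $K_A$. The main point is that $H_r$ acts on $f$ by translations supported at the single prime $r$.

\begin{proposition}\label{key}
For each prime $r$ and $s\in H_r$ there is $t\in\Q_r$ with $\sigma_sf=f^{u(t)}$. If $r\ge5$ and $A_r=1$, one can take $t=0$.
\end{proposition}

\begin{proof}
First note that for $r\ge5$, any $X$ as in Lemma \ref{local} fixes $f$. Indeed $f^X$ is normalized, so $f^X/f\in\mu_{r^\infty}$ is also a $24$th root of unity. By (M1) there are three cases.

\smallskip\noindent\emph{Case 1: $r\ge5$ and $|A_r|\le r$.}
If $g_r=1$, then $\diag(s^{-1},1)$ fixes $(g,h)$, hence $f$. So does the scalar $s$, and therefore $\sigma_sf=f$. Otherwise $h_r=g_r^j$ for some $j$. Then $\diag(1,s)u(j(1-s))$ fixes $(g,h)$, hence $f$, as required.

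\smallskip\noindent\emph{Case 2: $r=13$ and $13^2$ divides $|A|$.}
By (M4), $A\cong(\Z/13)^2$ lies in a Sylow subgroup $P$ and contains $Z(P)$. The group $P$ induces on $A$ all transvections with axis $Z(P)$. An element acting as a scalar $c$ on $P/Z(P)$ normalizes $A$, and acts by $c$ on $A/Z(P)$ and by $c^2$ on $Z(P)$. So every automorphism of $A$ preserving $Z(P)$ is a scalar times a conjugation in $\M$.

There is $t\in\Z_{13}$ such that $g\mapsto g$, $h\mapsto g^th^s$ preserves $Z(P)$. Namely, take $t=0$ if $Z(P)=\langle g\rangle$, and $t=j(s-1)$ if $Z(P)=\langle g^jh\rangle$. Lemma \ref{local} applies to a scalar multiple of $\diag(1,s)u(t)$. Hence $\diag(1,s)u(t)$ fixes $f$.

\smallskip\noindent\emph{Case 3: $H_r=(\Z_r^\times)^2$.}
Write $s=l^2$ with $l\in\Z_r^\times$. Proposition \ref{trans} gives $\sigma_sf=f^{d(l)}=f^{u(t)}$ for some $t\in\Q$. For each $\nu$ with $a_\nu\ne0$, let $\varepsilon_\nu(s)$ be the prime-to-$r$ part of the root of unity $\sigma_s(a_\nu)/a_\nu=e(\nu t)$. It suffices to prove that all $\varepsilon_\nu(s)=1$, for then $t$ may be replaced by $t_r$.

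Since $H_r$ fixes the roots of unity of order prime to $r$, each $\varepsilon_\nu$ is a continuous homomorphism on $H_r$. For $r=2,3$ the group $H_r$ is pro-$r$, and we are done.

For $r=5,7,11$, the prime-to-$r$ part of $H_r$ has prime order $p=(r-1)/2$. So
\begin{equation}\label{two}
f^{d(l)}=f^{u(t_r)u(t_p)},\qquad \varepsilon_\nu(s)=e(\nu t_p),\qquad f^{u(pt_p)}=f.
\end{equation}
We claim that
\begin{equation}\label{claim}
f^{u(t_p)}\in\C^\times f.
\end{equation}
Granting this, $\varepsilon_\nu(s)$ is independent of $\nu$. If $a_0\ne0$, it equals $\varepsilon_0(s)=1$. If $a_0=0$, the leading coefficient is $\zeta\sqrt c$ by Lemma \ref{unit}. Since $s$ is a square, $\sigma_s$ fixes $\sqrt c$, and $\sigma_s\zeta/\zeta\in\mu_{r^\infty}$. So again $\varepsilon_\nu(s)=1$. It remains to prove \eqref{claim}, and we may assume that $f$ is nonconstant.

\smallskip\noindent\emph{Proof of \eqref{claim} for $r=7,11$.}
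By (M3), $|A_p|\le p$. Let $E=\{X\in\SL_2(\Q_p):f^X\in\mu f\}$. Suppose $X\in\SL_2(\Z_p)$ preserves the kernel of the map $\Z_p^2\to A_p$ given by $(g_p,h_p)$. Then $X$ acts on the pair $(g,h)$ as a scalar does, so $X\in E$ by Lemma \ref{equiv}. Thus $E$ contains an Iwahori subgroup. It is therefore a parabolic subgroup of the affine Tits system of $\SL_2(\Q_p)$ \cite[Chapter II, \S1]{Se}, and so is its own normalizer.

The element $d(l)u(-t_r)u(-t_p)$ fixes $f$, so its $p$-component $u(-t_p)$ normalizes $E$. Hence $u(t_p)\in E$.

\smallskip\noindent\emph{Proof of \eqref{claim} for $r=5$.}
Here $p=2$. Let $S$ be the stabilizer of $f$ in $\SL_2(\Af)$. It is open, so by strong approximation it is the closure of $S\cap\SL_2(\Q)$. By (V3) the latter group contains some $\Gamma(N)$ with finite index. Hence $S$ is compact. Put $n=u(t_2)$. Then $n^2\in S$, and we may assume $n\notin S$.

For $y\in\SL_2(\Z_2)$, the function $f^y$ is a normalized trace for a pair generating $A$. Applying \eqref{two} to it gives $t_5(y)\in\Q_5$ and $t_2(y)\in\Q_2$; for $y=1$ we use $t_5,t_2$. With $n_y=y\,u(t_2(y))\,y^{-1}$ we obtain
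\[ d(l)\,u(-t_5(y))\,n_y^{-1}\in S,\qquad n_y^2\in S. \]
Comparing with $y=1$ gives $u(t_5(y)-t_5)\cdot n_yn^{-1}\in S$. The first factor topologically generates a pro-$5$ group. The second commutes with it and lies in a compact subgroup of $\SL_2(\Q_2)$. Such a subgroup is conjugate under $\GL_2(\Q_2)$ into $\SL_2(\Z_2)$, so it has order prime to $5$. Therefore both factors lie in $S$, and
\begin{equation}\label{allcusps}
f^{n_y}=f^n\qquad\text{for all }y\in\SL_2(\Z_2).
\end{equation}

Let $\delta\in\GL_2(\Q)^+$ represent an element of $\Gamma_f$. Then $\delta n\delta^{-1}$ is a unipotent element of $\SL_2(\Q_2)$, so it lies in $U=y\,u(\Q_2)\,y^{-1}$ for some $y\in\SL_2(\Z_2)$. Both $\delta n\delta^{-1}$ and $n_y$ have order two in $U/(U\cap S)\cong\Q_2/\Z_2$, so they are equal there. By \eqref{allcusps}, $f^{\delta n\delta^{-1}}=f^n$. Since $f^\delta=f$, this says that $f^n$ is invariant under $\delta$.

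By (V3), $f^n=R(f)$ for a rational function $R$. As $f^n$ is a translate of $f$ and $n^2\in S$, we have $R(R(f))=f$. So $R$ is a M\"obius transformation.

Choose $\gamma\in\SL_2(\Z)$ such that $f\circ\gamma$ has a pole at $\infty$, and let $y$ be its image in $\SL_2(\Z_2)$. By \eqref{allcusps},
\[ R(f\circ\gamma)=f^{n_y\gamma}=(f\circ\gamma)^{u(t_2(y))}. \]
Both $f\circ\gamma$ and this translate have a pole at $\infty$, so $R$ is affine. Both have constant term zero by (V2), so $R$ is multiplication by a constant. This proves \eqref{claim}.
\end{proof}

\begin{proof}[Proof of parts \textup{(2)} and \textup{(3)} of Theorem \ref{main}]
Each $H_r$ is procyclic. Choose a topological generator $s_r$, and $t_r\in\Q_r$ as in Proposition \ref{key}, with $t_r=0$ for almost all $r$. Define $k\in\Af$ by $k_r=t_r/(1-s_r)$. In $\GL_2(\Q_r)$ we have $u(k_r)\diag(1,s_r)=\diag(1,s_r)u(k_rs_r)$, and $t_r+k_rs_r=k_r$. The other components of $u(k)$ commute with $\diag(1,s_r)$. So $\sigma_{s_r}$ fixes $f^{u(k)}$ for every $r$.

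Replace $k$ by a rational number giving the same function. Then $f_k(\tau)=f(\tau+k)$ is fixed by $\prod_rH_r$, so its coefficients lie in $K_A$. They are sums of roots of unity, hence algebraic integers. This proves (2).

The function $f_k$ is fixed by all scalars and all $\diag(1,l^2)$, hence by all $d(l)$. Choose $m$ with $f_k\in\cF_m$. Then $f_k$ is invariant under every element of $\SL_2(\Z)$ that is diagonal modulo $m$. Equivalently, $f_k(m\tau)$ is invariant under $\Gamma_0(m^2)$. This proves (3).
\end{proof}

\section{The three square roots are needed}

We exhibit normalized traces no translate of which has coefficients in $\Q(\zeta_{24})$. Explicit irrational expansions can be found in \cite{IT}.

Let $x\in25A$. Then $T_x$ is the rational Hauptmodul of $\Gamma_0(25)+$, so it has degree two on $X_0(25)$. The four cusps of $X_0(25)$ with denominator $5$ are defined over $\Q(\zeta_5)$ and are Galois conjugate. As $T_x$ cannot take the same value at all four, $T_x(1/5)$ is an irrational element of $\Q(\zeta_5)$. It is the constant term of a normalized trace for $(x^5,x)$, and translation does not change it. So $\sqrt5$ is needed.

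For $r=7,11$, let $A$ be the normal subgroup $r^2$ of the maximal subgroup $(7^2{:}(3\times2A_4)\times L_2(7)).2$ or $11^2{:}(5\times2A_5)$ of $\M$ \cite{ATLAS}. Its nontrivial elements lie in class $7A$ or $11A$. So a normalized trace $f$ for a generating pair has leading term $\zeta q^{-1/r}$ with $\zeta\in\mu$. By the first remark in the proof of Proposition \ref{key}, $f$ is fixed by the kernel of $\GL_2(\Z_r)\to\GL_2(\F_r)$. In particular the $r$-part of $\zeta$ has order dividing $r$.

Suppose a translate of $f$ had coefficients in $\Q(\zeta_{24})$, and let $s$ topologically generate $\Z_r^\times$. Then $\sigma_sf=f^{u(t)}$ for some $t\in\Q_r$, and comparing leading coefficients gives $t\in\Z_r$. The stabilizer of $\mu f$ in $\GL_2(\Z_r)$ is the preimage of a subgroup of $\PGL_2(\F_r)$. This subgroup contains the image of $\diag(1,s)u(-t)$, which has order $r-1$. It also contains the alternating group of degree $4$ (for $r=7$) or $5$ (for $r=11$) induced by $N_\M(A)$. By Dickson's list of subgroups it is all of $\PGL_2(\F_r)$.

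The groups $\GL_2(\Z_p)$ with $p\ne r$ also preserve $\mu f$. So $\SL_2(\Z)$ acts on $f$ by a character, necessarily of order dividing $12$. This contradicts the leading exponent $-1/r$, and completes the proof of Theorem \ref{main}. \qed

\end{document}
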